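# The sharp robust uncertainty principle for random spikes and sines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the norm of a random $pN\times qN$ submatrix of the discrete Fourier matrix. For $p+q\le1$ it is $\sqrt{p(1-q)}+\sqrt{q(1-p)}+o(1)$. Consequently, the quantitative robust uncertainty principle of Candès and Romberg holds up to the optimal size $|T|+|\Omega|=(1-o(1))N$, with the optimal energy constant. The failure probability is $e^{-c\sqrt N}$, and the conclusion survives the addition of any $c\sqrt N$ spikes and sines. Both orders are best possible. The results extend to pairs of bases with polylogarithmically small coherence and to equiangular tight frames.

## 1. Introduction

Let $F$ be the unitary $N\times N$ Fourier matrix, and write $\hat f=Ff$. For a matrix $U$, let $U_{\Omega T}$ be the submatrix with rows $\Omega$ and columns $T$. Then $\|F_{\Omega T}\|^2$ is the largest fraction of its energy that a signal supported on $T$ can place on the frequencies $\Omega$.

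### Previous results

Donoho and Stark [2] proved $\|F_{\Omega T}\|<1$ whenever $|T|+|\Omega|<2\sqrt N$. For prime $N$, Tao [3] extended this to $|T|+|\Omega|\le N$, without a quantitative bound.

Candès and Romberg [1] proved that random sets with
$$|T|+|\Omega|\le \frac{cN}{\sqrt{(\beta+1)\log N}}$$
satisfy $\|F_{\Omega T}\|^2\le\frac12$ with probability $1-O(N^{-\beta}\log N)$. For a unitary matrix with entries bounded by $\mu$, their range is of order $\mu^{-2}(\log N)^{-5/2}$.

To our knowledge, the best norm bounds for two random sets are due to Tropp [4]. He proved $\|F_{\Omega T}\|^2\le\frac12$ with probability $1-\exp(-N^{1/2-\varepsilon})$ when $|T|+|\Omega|\le e^{-C/\varepsilon}N$. For $|T|=|\Omega|=pN$ with $p$ small he obtained the bound $9\sqrt p$. He conjectured that the true limit is $2\sqrt{p(1-p)}$, the "quartercircle law".

Farrell [5] found the limiting empirical distribution of the singular values. Haikin, Zamir and Gavish [6] conjectured the same limit for random subsets of equiangular tight frames. This was proved by Magsino, Mixon and Parshall [7] for real frames of redundancy two, and by Kunisky [8] in general. These theorems allow $o(N)$ outlying singular values, so they give no uncertainty principle. The limit of the extreme singular values is known for Haar unitaries [9]. For Fourier matrices and equiangular frames it is posed as open in [8, Problems 2 and 5].

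Recently, Chen et al. [10] proved $\ell_1$ recovery from random rows of a bounded unitary matrix on random supports of sufficiently small constant density. That result determines neither the norm nor the threshold.

### New results

For $p,q\in[0,1]$ put
$$\sigma(p,q)=\begin{cases}\sqrt{p(1-q)}+\sqrt{q(1-p)},&p+q\le1,\\ 1,&p+q\ge1.\end{cases}$$
A *random set of density $p$* in $[N]$ means either a uniform subset of size $pN$, or a set containing each point independently with probability $p$. Our results hold in both models.

**Theorem 1.** For each $\varepsilon\in(0,1)$ there are $c,K,N_0>0$ with the following property. Let $N\ge N_0$, and let $U$ be an $N\times N$ unitary matrix with $\mu:=\max|U_{kl}|\le(\log N)^{-K}$. Let $T,\Omega$ be independent random sets of densities $p,q$. With probability at least $1-e^{-c/\mu}$:

(a) $\|U_{\Omega'T'}\|\le\sigma(p,q)+\varepsilon$ for all $T',\Omega'$ with $|T'\setminus T|+|\Omega'\setminus\Omega|\le c/\mu$;

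(b) if $p,q\ge\varepsilon$, then $\|U_{\Omega T}\|\ge\sigma(p,q)-\varepsilon$.

Taking $U=F$ and $p=q\le\frac12$ gives the limit conjectured by Tropp. The theorem also gives the sharp form of the uncertainty principle in [1].

**Corollary 2.** Let $\delta=p+q\le1$ and $N\ge N_0(\varepsilon)$. The following hold with probability at least $1-e^{-c(\varepsilon)\sqrt N}$.

(i) Every $f$ supported on $T$ satisfies $\|\hat f\,1_{\Omega^c}\|^2\ge((1-\delta)^2-\varepsilon)\|f\|^2$. The same holds with time and frequency exchanged.

(ii) If $\delta\le1-1/\sqrt2-\varepsilon$, then $\|F_{\Omega T}\|^2\le\frac12$.

(iii) If $\delta\le1-\varepsilon$, the spikes in $T$ and the sines in $\Omega$ are linearly independent. Moreover, for almost every choice of coefficients, their linear combination has no other representation by at most $|T|+|\Omega|$ spikes and sines.

**Sharpness.**

- Theorem 1(b) with $p=q$ shows that the constants in (i) and (ii) are optimal. The threshold in (iii) is optimal by dimension counting.
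- If $N=m^2$, the indicator of $m\mathbb Z_N$ is its own Fourier transform. So adding $2\sqrt N$ indices can always raise the norm to $1$.
- If also $p,q\ge\varepsilon$ and $N$ is large, this subgroup lies in both $T$ and $\Omega$ with probability at least $(\varepsilon/2)^{2\sqrt N}$. So the exponent $\sqrt N$ in the probability cannot be improved for general $N$.
- A logarithmic coherence assumption is necessary. Let $U$ be block diagonal with Fourier blocks of order $m^2$, so that $\mu=1/m$. Take $m\asymp\log N$ with a small implied constant. In the independent model, with probability tending to one, some block has its subgroup in both sets, and the norm is $1$.

We do not determine the best exponent $K$, and we do not address $\ell_1$ recovery.

### The general theorem

Fix $r\ge1$ and $\eta\in(0,\frac12)$. The *parameters* are numbers $\gamma_j\in[\eta,1]$ and $p_j\in[\eta,1-\eta]$ for $1\le j\le r$. A *$\mu$-system* consists of vectors $\varphi_1,\dots,\varphi_n\in\mathbb C^d$ and a partition $[n]=I_1\cup\dots\cup I_r$ such that
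$$\sum_{k\in I_j}\varphi_k\varphi_k^*=I\quad\text{for all }j,\qquad |\varphi_k^*\varphi_l-\gamma_k1_{k=l}|\le\mu\quad\text{for all }k,l. \tag{1}$$
Here and below, an index $k\in I_j$ inherits all quantities attached to its class $j$.

Let $\xi_k$ be independent Bernoulli$(p_k)$ variables, and let $J=\{k:\xi_k=1\}$. Write $H_S=\sum_{k\in S}\varphi_k\varphi_k^*$ and $H=H_J$. Note that $\|\varphi_k\|\le1$ and $0\preceq H\preceq rI$. Define
$$y_p(s)=\frac{s-1+\sqrt{(s-1)^2+4ps}}2,\qquad Y(g)=\sum_{j=1}^r\frac{y_{p_j}(\gamma_jg)}{\gamma_j},\qquad \Lambda=\inf_{g>0}\frac{1+Y(g)}g .$$

**Theorem 3.** For each $\varepsilon>0$ there are $c,K,n_0>0$, depending only on $r,\eta,\varepsilon$, with the following property. For every $\mu$-system with $n\ge n_0$ and $n^{-1/2}\le\mu\le(\log n)^{-K}$, with probability at least $1-e^{-c/\mu}$,
$$\Lambda-\varepsilon\le\|H_J\|\le\max_{|S|\le c/\mu}\|H_{J\cup S}\|\le\Lambda+\varepsilon .$$

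Section 6 derives Theorem 1 from this, as well as both spectral edges for equiangular tight frames.

### Method and tools

The proof has three steps.

1. Sections 2 and 3 compute the first $c\log(1/\mu)$ moments of the spectral measure of each $\varphi_k$.
2. Section 4 is the main new step. It compares the two values of each $\xi_k$ to obtain a trace inequality for polynomials of degree $\mu^{-\theta}$. This excludes all outliers.
3. Section 5 proves stability under adding $c/\mu$ vectors, and converts this stability into the probability bound.

Several ingredients come from earlier work. Polynomial extrapolation in a sampling density goes back to Bourgain and Tzafriri [11]. We use Maurey's empirical method as in [12]. Identity (7) is the coherent potential expansion from physics [13]. The formula for $\Lambda$ is of the type known for norms of free sums [14].

Besides Hoeffding's and Khintchine's inequalities and concentration on the unitary group [16], we use three standard results.

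- *Markov's polynomial inequality.* A polynomial $P$ of degree at most $m$ satisfies $\|P'(0)\|\le2m^2\max_{[0,1]}\|P\|$. By duality, this holds for coefficients in any normed space.
- *Pringsheim's theorem.* A power series with nonnegative coefficients and finite positive radius of convergence $\rho$ is singular at $\rho$.
- *Talagrand's inequality* [15]. For a product measure on $\{0,1\}^n$ and a nonempty set $\mathcal A$, put
$$d(\xi,\mathcal A)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \min_{\xi'\in\mathcal A}\sum_{k:\,\xi_k\ne\xi_k'}\alpha_k .$$
Then $\mathbb P(\mathcal A)\,\mathbb P(d(\xi,\mathcal A)\ge u)\le e^{-u^2/4}$.

In Sections 2–5, the letter $q\ge2$ denotes a moment exponent.

## 2. Products with a centered diagonal matrix

In this section $B$ is a deterministic Hermitian $n\times n$ matrix with $\|B\|\le1$ and all $|B_{kl}|\le\mu\le1$. The matrix $X=\operatorname{diag}(x_k)$ has independent, centered, complex entries with $|x_k|\le1$. All constants are absolute.

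**Lemma 4.** For each $l$, let $f_l$ be a polynomial in $x$ of degree at most $m$ that does not involve $x_l$. If $\sum_l|f_l|^2\le A^2$ always, then
$$\Big\|\sum_lx_lf_l\Big\|_{L^q}\le C(m+1)^2A\sqrt q .$$

*Proof.* Let $\mathbb E^S$ integrate out the variables indexed by $S$. For $u\in[0,1]$ set
$$P(u)=\sum_{S\subset[n]}u^{|S|}(1-u)^{n-|S|}\sum_{l\in S}x_l\,\mathbb E^Sf_l .$$
Conditionally on the variables outside $S$, the inner sum has independent centered terms. By Jensen's inequality its coefficient vector has norm at most $A$. Hoeffding's inequality and the triangle inequality give $\|P(u)\|_{L^q}\le CA\sqrt q$.

A monomial $\prod_kx_k^{a_k}$ of $f_l$ contributes to $P(u)$ the term
$$u\,x_l\prod_{k:\,a_k>0}\big((1-u)x_k^{a_k}+u\,\mathbb Ex_k^{a_k}\big).$$
So $P$ has degree at most $m+1$, and $P'(0)=\sum_lx_lf_l$. Apply Markov's polynomial inequality. ∎

**Lemma 5.** There is $D\ge4$ such that, for $m\ge0$ and deterministic vectors with $\|a\|_2,\|b\|_2\le1$,
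$$\|a^*X(BX)^mb\|_{L^q}\le D^{m+1}\sqrt q\,\big(\min(\|a\|_\infty,\|b\|_\infty)+\mu\big).$$
In particular, $\rho_t(l):=(B(XB)^t)_{ll}$ satisfies
$$\|\rho_t(l)\|_{L^q}\le2D^t\mu\sqrt q\qquad(t\ge0). \tag{2}$$

*Proof.* Inequality (2) is trivial for $t=0$. For $t\ge1$ it is the case $m=t-1$, $a=b=Be_l$.

We use induction on $m$. By taking adjoints, it suffices to prove the bound with $\|a\|_\infty$. Let $X_l$ be $X$ with $x_l$ replaced by zero, and put $v_m(l)=((BX_l)^mb)_l$. Telescoping $(BX)^m-(BX_l)^m$ in the two possible orders gives
$$\begin{aligned}((BX)^mb)_l-v_m(l)&=x_l\sum_{t<m}((BX_l)^tB)_{ll}\,((BX)^{m-1-t}b)_l\\&=x_l\sum_{t<m}\rho_t(l)\,v_{m-1-t}(l).\end{aligned}$$
The first line gives $|v_m(l)|\le\sum_{t\le m}|((BX)^tb)_l|$, so $\|v_m\|_2\le m+1$. The second gives
$$a^*X(BX)^mb=\sum_lx_l\bar a_lv_m(l)+\sum_{t<m}\sum_l\bar a_lx_l^2\rho_t(l)v_{m-1-t}(l).$$

By Lemma 4, the first sum has $L^q$ norm at most $C(m+1)^3\sqrt q\,\|a\|_\infty$. Choose $D$ so that $C(m+1)^3\le D^{m+1}$ for all $m$.

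By Cauchy–Schwarz, the $t$-th term of the second sum has modulus at most $(m-t)(\sum_l|a_l|^2|\rho_t(l)|^2)^{1/2}$. The triangle inequality in $L^{q/2}$ and the inductive bound (2) show that the second sum has $L^q$ norm at most
$$2\mu\sqrt q\sum_{t<m}(m-t)D^t\le4D^m\mu\sqrt q\le D^{m+1}\mu\sqrt q .\qquad∎$$

**Lemma 6.** If $\log n\le\mu^{-1/16}$ and $m\ge1$, then
$$\mathbb E\max_{|S|\le1/\mu}\|(B(XB)^m)_{SS}\|\le CD^m\mu^{1/32}.$$

*Proof.* Let $s=\min(n,\lfloor1/\mu\rfloor)$ and
$$\mathcal U=\{Bu:\|u\|_2\le1,\ |\operatorname{supp}u|\le s\}.$$
It suffices to bound $\mathbb E\sup_{a,b\in\mathcal U}|a^*X(BX)^{m-1}b|$. Each $a\in\mathcal U$ has $\|a\|_2\le1$ and $\|a\|_\infty\le\mu\sqrt s\le\sqrt\mu$.

Put $\tau=\mu^{3/4}$ and $\zeta=\mu^{1/16}$. Write $a=a^\flat+a^\sharp$, where $a^\flat$ is obtained by projecting each coordinate onto the disc of radius $\tau$. Both $a\mapsto a^\flat$ and $a\mapsto a^\sharp$ are coordinatewise $1$-Lipschitz and do not increase moduli. Also $|\operatorname{supp}a^\sharp|\le\tau^{-2}$. We construct Euclidean nets inside the two image sets $\mathcal U^\flat$ and $\mathcal U^\sharp$.

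By the volume bound, $\mathcal U$ has a $\zeta$-net of size at most $n^s(3/\zeta)^{2s}$. Hence $\mathcal U^\flat$ has a $\zeta$-net of log-cardinality at most $C\mu^{-17/16}$.

Next, $\mathcal U$ lies in the convex hull of the $4n$ vectors $\pm\sqrt{2s}\,Be_k$ and $\pm i\sqrt{2s}\,Be_k$. These have $\ell_4$ norm at most $\sqrt2$, because $\|Be_k\|_4^4\le\mu^2$. Given $a\in\mathcal U$, draw $w=\lceil\mu^{-7/8}\rceil$ independent samples from a distribution on these vectors with mean $a$. By symmetrization and Khintchine's inequality, their average has expected $\ell_4$ distance at most $Cw^{-1/2}$ from $a$. Thus $\mathcal U$ is covered by $(4n)^w$ balls in $\ell_4$ of that radius.

If $a,\tilde a\in\mathcal U$ lie in the same ball, Hölder's inequality gives
$$\|a^\sharp-\tilde a^\sharp\|_2\le(2\tau^{-2})^{1/4}\|a-\tilde a\|_4\le C\mu^{-3/8+7/16}=C\zeta .$$
So $\mathcal U^\sharp$ has a $C\zeta$-net of log-cardinality at most $C\mu^{-15/16}$.

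Split the bilinear form into four terms according to $\flat$ and $\sharp$. Passing to the nets costs $C\zeta$, since $\|X(BX)^{m-1}\|\le1$. For any $M$ random variables and $q=\max(2,\log M)$, we have $\mathbb E\max|Z_i|\le e\max\|Z_i\|_{L^q}$. By Lemma 5, the $\sharp\sharp$ term therefore contributes at most
$$CD^m\mu^{-15/32}\mu^{1/2}=CD^m\mu^{1/32}.$$
Each other term contributes at most $CD^m\mu^{-17/32}\tau=CD^m\mu^{7/32}$. ∎

## 3. Local moments

From now on, constants may depend on $r,\eta,\varepsilon$. They are uniform over the compact set of parameters.

### Scalar identities

Since $(s-1)^2+4ps=(s-1+2p)^2+4p(1-p)$, the function $y_p$ is convex and real analytic on $\mathbb R$. For $s\ge0$ it satisfies $ps\le y_p(s)\le s$ and $y_p(s)>s-1$. Hence $\eta\le\Lambda\le r$. The ratio $(1+Y(g))/g$ tends to $\infty$ as $g\to0$ and to $r$ as $g\to\infty$, uniformly in the parameters. So $\Lambda$ is continuous in the parameters.

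For $\lambda>\Lambda$, the convex function $1+Y(g)-\lambda g$ equals $1$ at zero and is negative at some $g>0$. Its first positive zero $g=g(\lambda)$ is its only zero with negative derivative. Thus
$$\lambda g=1+Y(g),\qquad Y'(g)<\lambda. \tag{3}$$
By the implicit function theorem, $g$ is real analytic in $\lambda>\Lambda$, and jointly continuous in $\lambda$ and the parameters. For $\omega\in\{0,1\}$ put
$$s_j=\gamma_jg,\qquad y_j=y_{p_j}(s_j),\qquad \Delta_j(\omega)=\frac1{1+y_j-s_j\omega},\qquad h_j=\frac{\Delta_j(1)}{\Delta_j(0)}>1 .$$
The quadratic equation $y_j(1+y_j-s_j)=p_js_j$ gives
$$p_j\Delta_j(1)+(1-p_j)\Delta_j(0)=1. \tag{4}$$
Differentiating (4) in $s_j$ gives $y_{p_j}'(s_j)=p_jh_j^2/(1-p_j+p_jh_j^2)$. So (3) implies
$$\sum_{j=1}^r\frac{p_jh_j^2}{1-p_j+p_jh_j^2}=Y'(g)<\lambda. \tag{5}$$
Directly from the definitions,
$$s_j\Delta_j(1)=h_j-1,\qquad s_j\Delta_j(0)=1-1/h_j. \tag{6}$$

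### Approximation of the moments

Let $\Phi$ be the matrix with columns $\varphi_k$.

**Lemma 7.** There are a constant $L\ge2$ and numbers $M_t(j,\omega)$, continuous in the parameters, with the following properties.

(a) For every $\mu$-system, $R_t:=\Phi^*H^t\Phi-\operatorname{diag}(M_t(k,\xi_k))$ satisfies
$$\|(R_t)_{kk}\|_{L^q}\le L^{t+1}\mu\sqrt q .$$
If $\log n\le\mu^{-1/16}$ and $s\le1/\mu$, then also
$$\mathbb E\max_{|S|\le s}\|(R_t)_{SS}\|\le L^{t+1}(s\mu+\mu^{1/32}).$$

(b) We have $0\le M_t(j,\omega)\le\Lambda^t$. For $\lambda>\Lambda$,
$$\sum_{t\ge0}\frac{M_t(j,1)}{\lambda^{t+1}}=h_j-1,\qquad\sum_{t\ge0}\frac{M_t(j,0)}{\lambda^{t+1}}=1-\frac1{h_j}.$$

(c) $\limsup_{t\to\infty}\max_\omega M_t(1,\omega)^{1/t}=\Lambda$.

*Proof.* (a) The functions $y_p$ are analytic and uniformly bounded on the unit disc, and vanish at zero. By Rouché's theorem, for large complex $\lambda$ the equation $\lambda g=1+Y(g)$ has a unique solution with $|g|<2/|\lambda|$. This solution is analytic, nonzero, and agrees with $g(\lambda)$ for large real $\lambda$. Identity (4) remains valid for it. Define $M_t$ by the expansion at infinity
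$$s_j\Delta_j(\omega)=\sum_{t\ge0}M_t(j,\omega)\lambda^{-t-1}.$$
Cauchy's formula shows that these coefficients are continuous in the parameters.

Put $G=\Phi^*\Phi$, $\Gamma=\operatorname{diag}(\gamma_k)$ and $B=G-\Gamma$. Then $\|B\|\le r$ and $|B_{kl}|\le\mu$. Also put
$$Z=\operatorname{diag}(g\xi_k-y_k/\gamma_k),\qquad\Delta=\operatorname{diag}(\Delta_k(\xi_k))=(I-\Gamma Z)^{-1},\qquad X=Z\Delta .$$
Since $\Gamma X=\Delta-I$, identity (4) shows that the independent entries of $X$ are centered. From (1) and the equation for $g$, we obtain
$$g(\lambda-H)=I-\Phi Z\Phi^*,\qquad I-GZ=(I-BX)\Delta^{-1},\qquad G=(I-BX)\Gamma+B\Delta .$$
For large $|\lambda|$ it follows that
$$\Phi^*(\lambda-H)^{-1}\Phi=g(I-GZ)^{-1}G=g\Gamma\Delta+g\Delta\sum_{m\ge0}B(XB)^m\Delta. \tag{7}$$

Since $X=O(|g|)$, we can fix a constant radius $R>r$, within the region above, on which $|g|\le1$, $\|\Delta\|\le2$ and $\|X\|\le1/(2rD)$. Integrating (7) gives
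$$R_t=\frac1{2\pi i}\oint_{|\lambda|=R}\lambda^tg\,\Delta\sum_{m\ge0}B(XB)^m\Delta\,d\lambda .$$
For each fixed $\lambda$ on the contour, $B'=B/r$ and $X'=2rDX$ satisfy the hypotheses of Section 2, and
$$B(XB)^m=r(2D)^{-m}B'(X'B')^m .$$
The diagonal factors $\Delta$ increase the norm of a principal submatrix by a factor of at most four. Summing (2) over $m$ proves the first bound. For the second, use Lemma 6 for $m\ge1$ and $\|B_{SS}\|\le s\mu$ for $m=0$.

(b) For any parameters, $\mu$-systems exist with arbitrarily small $\mu$. Indeed, take independent Haar unitaries of orders $\lceil d/\gamma_j\rceil$, and let the $j$-th class be the columns of the $j$-th unitary restricted to its first $d$ rows. Each Gram entry is an $O(1)$-Lipschitz function of the unitaries, with mean $\gamma_k1_{k=l}+O(1/d)$. Concentration and a union bound give realizations with $\mu=O(\sqrt{\log d/d})$.

In such a system, fix $k\in I_j$. Average the spectral measure of $\varphi_k$ under $H$, conditionally on $\xi_k=\omega$. This gives a positive measure on $[0,r]$ of mass at most one. By (a), its moments tend to $M_t(j,\omega)$ as $\mu\to0$. Passing to a weak limit, we see that $M_t(j,\omega)$ is the moment sequence of such a measure. In particular it is nonnegative.

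The function $s_j\Delta_j(\omega)$ is real analytic for $\lambda>\Lambda$. By Pringsheim's theorem, its series in $1/\lambda$ converges to it throughout that range. So the limiting measure is supported on $[0,\Lambda]$, and $M_t\le\Lambda^t$. The two sums follow from (6).

(c) By (4), the coefficients of $\gamma_1g(\lambda)$ are $p_1M_t(1,1)+(1-p_1)M_t(1,0)$. If (c) failed, this series would extend $g$ to a positive real analytic function on $(\Lambda',\infty)$ for some $0<\Lambda'<\Lambda$. The identity $\lambda g=1+Y(g)$ would persist there. It forces $\lambda\ge\Lambda$ by the definition of $\Lambda$, a contradiction. ∎

## 4. Excluding outliers

We now prove Theorem 3. We may assume $\varepsilon<\eta$. Put $\lambda_i=\Lambda+i\varepsilon$. Below, $o(1)$ denotes a deterministic quantity tending to zero with $\mu$, uniformly over parameters and systems. By increasing $n_0$ we may assume that $\mu$ is as small as needed.

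**Proposition 8.** For suitable $K\ge16$ and $n_0$, we have $\mathbb P(\|H\|>\lambda_3)\le\frac14$.

*Proof.* Put $\lambda=\lambda_2$, and evaluate $g$ and $h_j$ at this point. By compactness, the $h_j$ are bounded and the gap in (5) is bounded below.

**Step 1: the local spectral measures.** Let $H_{k,\omega}$ be $H$ with $\xi_k$ set to $\omega$. Let $\nu_k^\omega$ be the spectral measure of $\varphi_k$ under $H_{k,\omega}$. It has mass at most one and does not depend on $\xi_k$.

Let $t_1$ be the largest integer with $(L/\eta)^{t_1+1}\le\mu^{-1/8}$, so that $t_1\asymp\log(1/\mu)$. Let $\mathcal G_k$ be the event that
$$\Big|\int x^t\,d\nu_k^\omega-M_t(k,\omega)\Big|\le\mu^{1/4}\Lambda^t\qquad\text{for all }t\le t_1,\ \omega\in\{0,1\}.$$
Lemma 7(a) with $q=1/\mu$ gives $\|(R_t)_{kk}\|_{L^q}\le\mu^{3/8}\Lambda^t$ for $t\le t_1$. The event $\xi_k=\omega$ has probability at least $\eta$ and is independent of $\nu_k^\omega$. Hence
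$$\mathbb P(\mathcal G_k^c)\le2(t_1+1)\eta^{-1}\mu^{1/(8\mu)}\le e^{-1/\mu}. \tag{8}$$

On $\mathcal G_k$, the moment of order $t_1$ gives
$$\nu_k^\omega((\lambda_1,\infty))\le2(\Lambda/\lambda_1)^{t_1}\le\mu^{2\theta} \tag{9}$$
for a constant $\theta\in(0,\frac12)$. Define
$$b=\lceil\mu^{-\theta}\rceil,\qquad\psi(x)=\sum_{t=0}^b\frac{x^t}{\lambda^{t+1}} .$$
To integrate $\psi$ over $[0,\lambda_1]$, use the definition of $\mathcal G_k$ for $t\le t_1$, and use $x^t\le\lambda_1^t$ for $t>t_1$. By Lemma 7(b), on $\mathcal G_k$,
$$\int_{[0,\lambda_1]}\psi\,d\nu_k^1\le h_k-1+o(1),\qquad\int_{[0,\lambda_1]}\psi\,d\nu_k^0\le1-\frac1{h_k}+o(1). \tag{10}$$

**Step 2: changing one coordinate.** Put $W_k^\omega=\int\psi\,d\nu_k^\omega$. These numbers could be exponentially large in $b$. Nevertheless, we claim that
$$W_k^1\le(h_k^2+o(1))\,W_k^0\qquad\text{on }\mathcal G_k. \tag{11}$$
Since $H_{k,1}-H_{k,0}=\varphi_k\varphi_k^*$, telescoping gives
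$$H_{k,1}^t-H_{k,0}^t=\sum_{u+v=t-1}H_{k,1}^u\varphi_k\varphi_k^*H_{k,0}^v .$$
Therefore
$$W_k^1-W_k^0=\iint Q(x,y)\,d\nu_k^1(x)\,d\nu_k^0(y),\qquad Q(x,y)=\sum_{u+v\le b-1}\frac{x^uy^v}{\lambda^{u+v+2}} .$$
For $x,y\ge0$ we have the two bounds
$$Q(x,y)\le\psi(x)\psi(y),\qquad Q(x,y)\le\frac b\lambda\big(\psi(x)+\psi(y)\big).$$
The second holds because each total degree occurs at most $b$ times, and $x^uy^v\le\max(x,y)^{u+v}$.

Use the first bound and (10) on the regions $x\le\lambda_1$ and $y\le\lambda_1$. Use the second bound and (9) on the region $x,y>\lambda_1$. This yields
$$W_k^1-W_k^0\le(h_k-1+o(1))W_k^0+\Big(1-\frac1{h_k}+o(1)\Big)W_k^1+\frac{b\mu^{2\theta}}\lambda(W_k^0+W_k^1).$$
Since $b\mu^{2\theta}=o(1)$, rearranging proves (11).

**Step 3: the trace inequality.** Put $W_k=\varphi_k^*\psi(H)\varphi_k=W_k^{\xi_k}$. By (11), on $\mathcal G_k$,
$$p_kW_k^1\le\Big(\frac{p_kh_k^2}{1-p_k+p_kh_k^2}+o(1)\Big)\big(p_kW_k^1+(1-p_k)W_k^0\big).$$
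Outside $\mathcal G_k$ we use $W_k^1\le\psi(r)\le C^b$. By (8), $C^b\,\mathbb P(\mathcal G_k^c)\le1$. Since $W_k^0$ and $W_k^1$ are independent of $\xi_k$, taking expectations gives
$$\mathbb E\,\xi_kW_k\le\Big(\frac{p_kh_k^2}{1-p_k+p_kh_k^2}+o(1)\Big)\mathbb EW_k+1 .$$

Now $\sum_k\xi_kW_k=\operatorname{Tr}H\psi(H)$. By (1), $\sum_{k\in I_j}W_k=\operatorname{Tr}\psi(H)$ for every $j$. Sum over $k$ and use (5). With $\lambda'=(\lambda+Y'(g))/2<\lambda$, we obtain
$$\mathbb E\operatorname{Tr}\big[(H-\lambda')\psi(H)\big]\le n .$$

On $[0,\lambda']$ we have $\psi(x)\le1/(\lambda-x)$. Hence $(x-\lambda')\psi(x)\ge-1$ for all $x\ge0$. For $x>\lambda_3$, the same function is at least $(\varepsilon/\lambda)(\lambda_3/\lambda)^b$. Since $d\le n$,
$$\mathbb P(\|H\|>\lambda_3)\le\frac\lambda\varepsilon(n+d)\Big(\frac\lambda{\lambda_3}\Big)^b\le Cn\exp(-c\mu^{-\theta}).$$
Take $K=\max(16,2/\theta)$. Then $\mu^{-\theta}\ge(\log n)^2$, so the right side tends to zero. ∎

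## 5. Completion of the proof of Theorem 3

### Adding arbitrary vectors

**Proposition 9.** There is a constant $\kappa>0$ such that, with $s=\lfloor\kappa/\mu\rfloor$, the event
$$\mathcal A=\{\|H_{J\cup S}\|\le\lambda_4\text{ for all }|S|\le2s\}$$
has probability at least $\frac12$.

*Proof.* Now put $\lambda=\lambda_4$ and $h=\max_jh_j(\lambda)$. Choose a constant $t_0$ with
$$r\sum_{t>t_0}\lambda_3^t\lambda^{-t-1}\le\frac1{4h}.$$
If $\kappa$ and $\mu$ are small enough, Lemma 7(a) shows that
$$V=\sum_{t\le t_0}\lambda^{-t-1}\max_{|S|\le2s}\|(R_t)_{SS}\|$$
has mean at most $1/(16h)$. Together with Proposition 8, this shows that $V\le1/(4h)$ and $\|H\|\le\lambda_3$ hold simultaneously with probability at least $\frac12$.

Assume both hold, and let $|S|\le2s$. We may take $S$ disjoint from $J$. Let $\Phi_S$ consist of the columns indexed by $S$. Expand $(\lambda-H)^{-1}$ in its Neumann series. Since $\xi_k=0$ on $S$ and $\|\Phi\|^2=r$, Lemma 7(b) gives
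$$\|\Phi_S^*(\lambda-H)^{-1}\Phi_S\|\le\Big(1-\frac1h\Big)+V+\frac1{4h}<1 .$$
Equivalently, $\Phi_S\Phi_S^*\prec\lambda-H$. Hence $\|H_{J\cup S}\|<\lambda$. ∎

### The upper tail

Fix any configuration $\xi$, any set $S$ with $|S|\le s$, and any unit vector $v$. The weights $|\varphi_k^*v|^2$ sum to $r$. Let $S'$ index the $s$ largest weights. Put $\alpha_k=|\varphi_k^*v|^2$ for $k\notin S'$, and $\alpha_k=0$ on $S'$. Then $\|\alpha\|_\infty\le r/s$, so $\|\alpha\|_2\le r/\sqrt s$.

By the definition of $d(\xi,\mathcal A)$, there is $\xi'\in\mathcal A$ with
$$\sum_{k:\,\xi_k\ne\xi'_k}\alpha_k\le\frac r{\sqrt s}\,d(\xi,\mathcal A).$$
Let $J'$ be the set selected by $\xi'$. Every index of $J\cup S$ outside $J'\cup S\cup S'$ appears in this sum with its full weight. Hence
$$v^*H_{J\cup S}v\le v^*H_{J'\cup S\cup S'}v+\frac r{\sqrt s}\,d(\xi,\mathcal A)\le\lambda_4+\frac r{\sqrt s}\,d(\xi,\mathcal A).$$
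The last expression does not depend on $v$ or $S$. Talagrand's inequality therefore gives
$$\mathbb P\Big(\max_{|S|\le s}\|H_{J\cup S}\|>\Lambda+5\varepsilon\Big)\le2\exp\Big(-\frac{\varepsilon^2s}{4r^2}\Big)\le e^{-c/\mu}.$$

### The lower tail

By Lemma 7(c), there are $t\ge1$ and $\omega$ with $M_t(1,\omega)>2(\Lambda-\varepsilon)^t$. By continuity and compactness, $t$ can be chosen bounded over all parameters. In particular, $t\le t_1$ for small $\mu$.

Taking traces in (1) gives $|I_1|\ge d\ge n(\eta-\mu)/r\ge c\mu^{-2}$. By (8), with probability at least
$$1-ne^{-1/\mu}-(1-\eta)^{|I_1|}\ge1-e^{-c/\mu},$$
all the events $\mathcal G_k$ hold and some $k\in I_1$ has $\xi_k=\omega$. For this $k$,
$$\|H\|^t\ge\varphi_k^*H^t\varphi_k\ge M_t(1,\omega)-\mu^{1/4}\Lambda^t\ge(\Lambda-\varepsilon)^t .$$
Replacing $\varepsilon$ by $\varepsilon/5$ and decreasing $c$ completes the proof of Theorem 3. ∎

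## 6. Consequences

Write $p=\sin^2\alpha$ and $q=\sin^2\beta$ with $\alpha,\beta\in(0,\pi/2)$. Then $\sigma(p,q)=\sin\min(\alpha+\beta,\pi/2)$. For $u>0$,
$$u\,y_p(1/u)=\tfrac12\big(1-u+|u-e^{2i\alpha}|\big). \tag{12}$$

### Proof of Theorem 1

The two bases $\{e_k\}$ and $\{U^*e_k\}$ form a $\mu$-system with $r=2$, $n=2N$ and $\gamma_1=\gamma_2=1$. Unitarity gives $\mu\ge N^{-1/2}$. After doubling $K$, the size assumptions of Theorem 3 hold.

The Gram matrix of a nonempty selection $(T,\Omega)$ is
$$\begin{pmatrix}I&U_{\Omega T}^*\\U_{\Omega T}&I\end{pmatrix},$$
so the corresponding operator $H$ has norm $1+\|U_{\Omega T}\|$. By (12),
$$\Lambda=1+\tfrac12\inf_{u>0}\big(|u-e^{2i\alpha}|+|u-e^{-2i\beta}|\big).$$
The chord from $e^{2i\alpha}$ to $e^{-2i\beta}$ has length $2\sin(\alpha+\beta)$. It crosses the real axis at $\cos(\alpha+\beta)/\cos(\alpha-\beta)$.

If $\alpha+\beta<\pi/2$, this point is positive, and the infimum is the length of the chord. Otherwise, by convexity, the infimum is the value $2$ at $u=0$. In both cases $\Lambda=1+\sigma(p,q)$. This proves Theorem 1 for independent sampling with $p,q\in[\eta,1-\eta]$.

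For the general case, choose $\eta<\varepsilon/2$ so that changing each argument by at most $2\eta$ changes $\sigma$ by at most $\varepsilon/2$. Give all indices independent uniform labels in $[0,1]$. Realize $T$ as the $pN$ indices with the smallest labels, or as those with labels at most $p$, according to the model. Do the same for $\Omega$. By Hoeffding's inequality, except with probability $4e^{-2\eta^2N}$, these sets lie between the independently sampled sets of densities $p\pm\eta$ and $q\pm\eta$.

Part (a) is trivial if $\max(p,q)>1-2\eta$. Otherwise, apply the case already proved to $(p+\eta,q+\eta)$ with accuracy $\varepsilon/2$. For (b), apply it to $(p-\eta,q-\eta)$. Both conclusions transfer because passing to a submatrix cannot increase the norm. ∎

### Proof of Corollary 2

Here $\mu=N^{-1/2}$. By Cauchy–Schwarz,
$$\sigma(p,q)^2\le(p+q)(2-p-q)=1-(1-\delta)^2,$$
with equality when $p=q$. Parts (i) and (ii) follow from Theorem 1(a) with a smaller $\varepsilon$.

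For (iii), apply Theorem 1(a) with accuracy $\varepsilon^2/4$. Since $\sigma\le1-\varepsilon^2/2$, the selected family $J$ is linearly independent, and it remains so after adding any one further spike or sine.

Let $\mathcal V$ be its span. Suppose that a family $J'\ne J$ with $|J'|\le|J|$ spans a space containing $\mathcal V$. Then $|J'|=|J|$ and the two spans coincide. So an element of $J'\setminus J$ lies in $\mathcal V$, a contradiction. Hence the signals in $\mathcal V$ with a competing representation lie in finitely many proper subspaces of $\mathcal V$, which have measure zero. ∎

### Equiangular tight frames

**Corollary 10.** For each $\varepsilon\in(0,\frac12)$ there are $c,K,n_0>0$ with the following property. Let $p,\gamma\in[\varepsilon,1-\varepsilon]$, $n\ge n_0$ and $n^{-1/2}\le\mu\le(\log n)^{-K}$. Let $G$ be an $n\times n$ orthogonal projection with $|G_{kl}-\gamma1_{k=l}|\le\mu$, and let $J$ be a random set of density $p$. With probability at least $1-e^{-c/\mu}$,
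$$|\lambda_{\max}(G_{JJ})-\sigma(p,\gamma)^2|\le\varepsilon,\qquad|\lambda_{\min}(G_{JJ})-(1-\sigma(p,1-\gamma)^2)|\le\varepsilon .$$

*Proof.* Factor $G=\Phi^*\Phi$ with $\Phi\Phi^*=I$, and apply Theorem 3 with $r=1$. Writing $\gamma=\sin^2\beta$, formula (12) gives
$$\Lambda=\tfrac12\inf_{u>0}\big(1-u\cos2\beta+|u-e^{2i\alpha}|\big).$$
For real $u$,
$$|u-e^{2i\alpha}|\ge\operatorname{Re}\big[(u-e^{2i\alpha})e^{2i\beta}\big]=u\cos2\beta-\cos(2\alpha+2\beta),$$
with equality at $u=\sin(2\alpha+2\beta)/\sin2\beta$.

If $\alpha+\beta<\pi/2$, this point is positive and $\Lambda=\sin^2(\alpha+\beta)$. Otherwise, convexity shows that $\Lambda$ is the value $1$ at $u=0$. So $\Lambda=\sigma(p,\gamma)^2$.

Applying the same result to $I-G$ gives the smallest eigenvalue. Sets of fixed size are handled by the coupling in the proof of Theorem 1. ∎

An equiangular tight frame of $n$ vectors in $\mathbb C^d$, scaled so that its Gram matrix is a projection, has $\gamma=d/n$. Its off-diagonal Gram entries have modulus $\sqrt{\gamma(1-\gamma)/(n-1)}\le n^{-1/2}$. So Corollary 10 applies with failure probability $e^{-c\sqrt n}$. For $p\le\min(\gamma,1-\gamma)$, the two edges are
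$$\big(\sqrt{\gamma(1-p)}\pm\sqrt{p(1-\gamma)}\big)^2 .$$
This includes the Paley frames asked about in [8].
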